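# The Hirsch conjecture fails in dimension nine

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lowest dimension in which a convex polytope was known to violate the Hirsch bound was 19. We show that the bound fails in every dimension $d\ge 9$. In fact, there are 9-polytopes with $n$ facets and diameter at least $(17/16-o(1))n$. More generally, raising the dimension by two increases the asymptotic ratio of diameter to number of facets by at least $1/16$. The proof combines an overlay of two graphs on a torus with a fixed-dimension substitute for Santos's strong $d$-step theorem. It uses no computer calculation.

## 1. Introduction

Polytopes are convex and bounded. Let $H(n,d)$ be the largest graph diameter of a $d$-polytope with $n$ facets. It is attained by a simple polytope [KS], and it is nondecreasing in $n$ (truncate a vertex). Put
$$c_d=\liminf_{n\to\infty} H(n,d)/n .$$
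The Hirsch conjecture asserted that $H(n,d)\le n-d$. It holds for $d\le3$ [Kl]. We address the problem of determining the dimensions in which it fails.

**Previous results.** Santos [Sa] found a counterexample in dimension 43. Matschke, Santos and Weibel [MSW] reached dimension 20, and Swirszcz et al. [S+] reached dimension 19 by a machine search. All three use the strong $d$-step theorem of [Sa]. It turns a 5-dimensional prismatoid with $n$ vertices and width at least six into a counterexample of dimension $n-5$.

Attempts to lower the dimension have therefore looked for smaller prismatoids. Criado and Santos [CS] found topological candidates, the smallest of which would have given dimension 9. Chen and Wiebe [CW] recently completed the proof that none of them is realizable.

In dimensions 7 to 18, the best lower bound we know of is $H(n,d)\ge n-d$, due to Holt, Klee and Fritzsche [HK, FH, Ho]. A disproof of the polynomial Hirsch conjecture by OpenAI is reported in [CW]; we know that work only through this report. It concerns growing dimension, since $H(n,d)=O(n)$ for fixed $d$ [La].

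**New results.**

**Theorem 1.** For every $k\ge3$, we have $c_{k+2}\ge c_k+\frac1{16}$.

**Theorem 2.** For every $d\ge 9$,
$$c_d\ \ge\ 1+\frac1{16}\left\lfloor\frac{d-7}{2}\right\rfloor\ \ge\ \frac{17}{16}.$$
In particular, the Hirsch bound fails in dimension $d$ for every sufficiently large number of facets. There is a 9-polytope with at most $322{,}036$ facets and diameter at least $322{,}053$.

This settles the Hirsch conjecture in dimensions 9 to 18. We do not settle dimensions 4 to 8.

**Method and credits.** A *spindle* is a polytope with two vertices, its apexes, such that each facet contains exactly one of them. It is the polar of a prismatoid, whose width is the distance between the apexes.

Using a reduction from [Sa], Santos, Stephen and Thomas [SST] study this distance in the overlay of two graphs on a surface. They prove that the sphere always forces a short path. They also point out, with an example from [MSW], that the torus does not.

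In Section 3 we use this idea on the torus $\partial A\times\partial B$, where $A$ and $B$ are polygons with $N$ sides. We obtain a 5-dimensional spindle whose apexes are at distance more than $N/8$. It is modelled on the 28-vertex prismatoid of [MSW]. Prismatoids of linear width were first constructed by Davies et al. [D+], and we claim no novelty for linear width or its rate. What we need is that all but twelve facets come from two planar polygons, which can be chosen with some freedom.

The main new step is in Section 4. We construct a $(k+2)$-polytope with about $N$ facets and a 2-face with $N$ sides, lying at distance about $c_kN$ from some vertex. Thus almost every facet also supplies a side of one distant polygon.

In Section 5 we substitute a copy of this polytope for each apex of the spindle. The spindle reuses the facets of the two polygons, so it adds $N/8$ to the diameter and only a constant to the number of facets.

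The last input is Holt's theorem that $c_7\ge1$ [Ho]. For completeness, Section 6 derives it from the Klee–Walkup polytope.

## 2. Preliminaries

A finite system of affine inequalities is *nondegenerate* at a feasible point if the inequalities tight there have linearly independent linear parts. It is nondegenerate if this holds at every feasible point. We use three standard facts.

**(F1) Stability.** Suppose a nondegenerate system defines a nonempty polytope. After a sufficiently small change of the coefficients, it is still nondegenerate and defines a polytope with the same tight sets at vertices. The vertices move continuously.

**(F2) Genericity.** Suppose a subsystem is nondegenerate at all its feasible points in a set $U$. For generic constant terms in the remaining inequalities, the whole system is nondegenerate in $U$.

Indeed, a minimal dependence among tight inequalities must involve one of the remaining ones. It then imposes one of finitely many nontrivial affine equations on their constant terms.

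**(F3) Relaxation.** Let $Y'$ arise from a polytope $Y$ by relaxing the constant terms by sufficiently small amounts. There is a map $\pi$ from vertices of $Y'$ to vertices of $Y$ such that every inequality tight at $w$ is tight at $\pi(w)$. It sends adjacent vertices to equal or adjacent vertices.

Indeed, by compactness, inequalities that are simultaneously tight for arbitrarily small relaxations are simultaneously tight on $Y$. Apply this to tight sets of rank $d$, and note that adjacent vertices share a tight set of rank $d-1$.

A *potential* on a polyhedron is a real function $\delta$ on its vertices that changes by at most 1 along each bounded edge. Thus $\operatorname{dist}(o,w)\ge\delta(w)-\delta(o)$.

### Cutting near a face

Let $P$ be a simple $d$-polytope and $R$ a face of codimension $k\ge1$. *Adapted coordinates* are affine coordinates $(a,z)\in\mathbb R^{d-k}\times\mathbb R^k$ in which the facets containing $R$ are given by $z_j\ge0$. Any affine coordinates on $R$ extend to adapted ones, and we regard $R$ as a subset of $\mathbb R^{d-k}$.

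Every other facet inequality has the form
$$f^0(a)+f^1(z)\ge0, \tag{1}$$
with $f^0$ affine and $f^1$ linear. Since $P$ is simple, each facet of $R$ is defined by exactly one $f^0$. All the other $f^0$ are strictly positive on $R$.

Let $w_1,\dots,w_m\in\mathbb R^k$ have positive entries, and let $\lambda_1,\dots,\lambda_m$ be affine functions of $a$. Put
$$Z=\{(a,\zeta):\ a\in R,\ \zeta\ge0,\ \langle w_i,\zeta\rangle\ge\lambda_i(a)\ \text{ for all } i\}, \tag{2}$$
$$P_\varepsilon=\{(a,z)\in P:\ \langle w_i,z\rangle\ge\varepsilon\lambda_i(a)\ \text{ for all } i\}.$$

Outside a bounded set, $Z$ equals $R\times\mathbb R^k_{\ge0}$. So it has one unbounded edge on each half-line $\{r\}\times\mathbb R_{\ge0}e_j$, where $r$ is a vertex of $R$, and no others. We call the endpoints of these edges the *entrances over $r$*.

**Lemma 3.** Suppose the system (2) is nondegenerate. Let $\delta$ be a potential on $P$, and let $F$ be a potential on $Z$ that equals $\delta(r)$ at every entrance over $r$, for every $r$. Then the following hold for all small $\varepsilon>0$.

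1. $P_\varepsilon$ is a simple $d$-polytope. Its vertices are those of $P$ outside $R$, together with one vertex for each vertex of $Z$.
2. Each bounded face of $Z$ corresponds to a face of $P_\varepsilon$ of the same combinatorial type. In the coordinates $(a,z/\varepsilon)$, its vertices converge to those of the face of $Z$ as $\varepsilon\to0$.
3. The functions $\delta$ and $F$ together form a potential on $P_\varepsilon$.

*Proof.* Choose $L>0$ so that $\langle w_i,\zeta\rangle>\lambda_i(a)$ for all $i$ whenever $\zeta\ge0$, $\sum\zeta_j\ge L$, and $a$ lies in the projection of $P$.

On $P\cap\{\sum z_j\ge\varepsilon L\}$ the new inequalities are strict, so $P_\varepsilon$ agrees with $P$ there. For small $\varepsilon$, every vertex of $P$ outside $R$ has $\sum z_j>\varepsilon L$.

On $\{\sum z_j\le\varepsilon L\}$, substitute $z=\varepsilon\zeta$. By (1), the system converges to that of $Z\cap\{\sum\zeta_j\le L\}$, together with inequalities that are nowhere tight. This limit is nondegenerate, so (F1) applies. This proves 1 and 2.

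It also shows that $P_\varepsilon$ has three kinds of edges:

- edges of $P$ disjoint from $R$;
- edges corresponding to bounded edges of $Z$;
- for each edge $wr$ of $P$ with $r\in R$ and $w\notin R$, an edge from $w$ to an entrance over $r$.

Statement 3 follows. ∎

## 3. Two graphs on a torus

Consider the eight open squares of $\ell_\infty$-radius $1/100$ centred at $(\pm1,\pm2)$ and $(\pm2,\pm1)$. A convex polygon is *$M$-admissible* if it has $8M$ vertices, $M\ge1$ in each square.

Such a polygon $A$ lies in $(-3,3)^2$ and has the origin in its interior. The vertices in each square are consecutive. Every vertex satisfies $1/3<|a_2/a_1|<3$.

Define a label $\alpha:\partial A\to[-M,M]$ as follows.

- The two open sides crossing the vertical axis have label $-M$.
- The two open sides crossing the horizontal axis have label $M$.
- In each quadrant, going from the vertical axis to the horizontal axis, the label rises by $1/2$ at each passage from an open side to a vertex or from a vertex to an open side.

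Open sides have integer labels, and vertices have non-integer labels. The four sides with label 0 join the two squares of a quadrant. We have
$$\alpha(a)<0\ \Rightarrow\ |a_1|<1.01,\qquad \alpha(a)>0\ \Rightarrow\ |a_1|>1.99, \tag{3}$$
$$|a_2|\ge3|a_1|\ \Rightarrow\ \alpha(a)=-M,\qquad |a_1|\ge3|a_2|\ \Rightarrow\ \alpha(a)=M. \tag{4}$$

Let $B$ be a second $M$-admissible polygon, with label $\beta$. Define $Y\subset\mathbb R^2\times\mathbb R^2\times\mathbb R$, in coordinates $(x,y,t)$, by four types of inequalities:
$$\begin{array}{ll}
(\mathrm A)& \langle\nu,x\rangle\le t\quad\text{for each side }\langle\nu,a\rangle\le1\text{ of }A;\\[2pt]
(\mathrm B)& \langle\nu,y\rangle\le 1-t\quad\text{for each side }\langle\nu,b\rangle\le1\text{ of }B;\\[2pt]
(+)& \pm y_1\le16t,\qquad \pm y_2\pm48x_1\le100t;\\[2pt]
(-)& \pm x_2\le16(1-t),\qquad \pm x_1\pm48y_1\le100(1-t).
\end{array}$$
All signs are independent, so $(+)$ and $(-)$ consist of six inequalities each.

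Types (A) and (B) say that $0\le t\le1$, $x\in tA$ and $y\in(1-t)B$. The only point of $Y$ with $t=0$ is $q^+=(0,0,0)$, where exactly (A) and $(+)$ are tight. The only point with $t=1$ is $q^-=(0,0,1)$, where exactly (B) and $(-)$ are tight.

**Proposition 4.** $\operatorname{dist}_Y(q^+,q^-)\ge M+3$.

*Proof.* For $0<t<1$, put $a=x/t\in A$ and $b=y/(1-t)\in B$. At such a point, at most two inequalities of type (A) and at most two of type (B) are tight.

Let $h(a)=100-48|a_1|$. This function exceeds 3 on both polygons. Types $(+)$ and $(-)$ read
$$|y_1|\le16t,\quad |y_2|\le t\,h(a);\qquad\quad |x_2|\le16(1-t),\quad |x_1|\le(1-t)\,h(b).$$
Hence $(+)$ is strict for $t\ge1/2$, and $(-)$ is strict for $t\le1/2$.

Two inequalities of type $(+)$ can be tight together in only two ways:

- both involve $y_2$, necessarily with the same sign, and then $a_1=0$;
- one involves $y_1$ and the other $y_2$, and then $16|b_2|=h(a)|b_1|$.

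In particular, if three are tight then $a_1=0$. For type $(-)$, the corresponding alternatives are $b_1=0$ and $16|a_1|=h(b)|a_2|$.

On the torus $\partial A\times\partial B$, consider the two systems of curves
$$\Gamma^+=\{16|b_2|=h(a)|b_1|\},\qquad \Gamma^-=\{16|a_1|=h(b)|a_2|\}.$$
By (3), a negative label gives $h/16>3$, and a positive label gives $h/16<1/3$. So (4) yields
$$\begin{array}{lll}
\text{on }\Gamma^+:& \alpha<0\Rightarrow\beta=-M,&\quad \alpha>0\Rightarrow\beta=M;\\[2pt]
\text{on }\Gamma^-:& \beta<0\Rightarrow\alpha=M,&\quad \beta>0\Rightarrow\alpha=-M.
\end{array}\tag{5}$$
Since vertices have non-integer labels, it follows that
$$\begin{array}{l}
\text{on }\Gamma^+,\text{ if $b$ is a vertex of $B$, then }\alpha(a)=0;\\[2pt]
\text{on }\Gamma^-,\text{ if $a$ is a vertex of $A$, then }\beta(b)=0.
\end{array}\tag{6}$$

We now follow paths of $Y$ in the overlay of two graphs on the torus. The first graph consists of $\Gamma^+$ and the circles on which $a$ is a vertex or $a_1=0$. The second is defined in the same way from $\Gamma^-$ and $b$.

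**Step 1. Every vertex other than $q^\pm$ has $(a,b)\in\partial A\times\partial B$.**

Suppose $t\le1/2$, so that $(-)$ is strict. Some inequality of type (B) is tight, because (A) and $(+)$ are all tight at $q^+$. Some inequality of type (A) is tight, because $x_2$ does not occur in (B) or $(+)$. The case $t\ge1/2$ is the same, using $q^-$ and $y_2$.

Each such vertex therefore has a label pair $(\alpha,\beta)$.

**Step 2. Along an edge $e$ avoiding $q^\pm$, the label pair changes by at most 1 in the $\ell_1$-norm.**

Let $I$ be the set of inequalities tight on all of $e$. It has rank 4, and it cannot contain both a $(+)$ and a $(-)$ inequality. Assume it contains no $(-)$ inequality. The other case is identical after exchanging the roles of $a$ and $b$, using $\Gamma^-$, $q^-$ and $y_2$.

The set $I$ contains an inequality of type (B), since otherwise $q^+\in e$.

*Case 1: $I$ contains an inequality of type (A).* Then $a$ and $b$ each stay on one closed side. If either is constant on $e$, the claim is immediate.

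Otherwise $I$ contains exactly one inequality of each of the types (A) and (B), and hence at least two of type $(+)$. The equation $a_1=0$ would force $a$ to be constant, so $(a,b)\in\Gamma^+$ throughout $e$. On the relative interior of $e$, both $a$ and $b$ lie in open sides, so the label pair is constant there. By (6), at an endpoint at most one of $a,b$ is a vertex. Each endpoint's label pair is thus within $1/2$ of the interior one.

*Case 2: $I$ contains no inequality of type (A).* Then $e$ is parallel to the $x_2$-axis, so $a_1$ and $b$ are constant on it. If $a_1=0$, both endpoints have $\alpha=-M$.

If $a_1\ne0$, at most two $(+)$ inequalities are tight. So $I$ consists of two of type $(+)$ and two of type (B). Then $b$ is a vertex and both endpoints lie over $\Gamma^+$. By (6), both have $\alpha=0$. In either situation the label pair does not change.

**Step 3. The neighbours of $q^+$ and of $q^-$ have label pairs in, respectively,**
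$$S^+=\big([-M,0)\times\{-M\}\big)\cup\big((0,M]\times\{M\}\big),$$
$$S^-=\big(\{M\}\times[-M,0)\big)\cup\big(\{-M\}\times(0,M]\big).$$

The inequalities tight along an edge at $q^+$ have rank 4 and are of types (A) and $(+)$. In particular, the edge does not end at $q^-$.

The edge is parallel to neither $y$-axis, so both $y_1$ and $y_2$ occur in its tight inequalities. Hence its other endpoint lies over $\Gamma^+$. By the rank condition, either $a$ is a vertex of $A$, or three $(+)$ inequalities are tight and $a_1=0$. In both cases $\alpha\ne0$, and (5) gives the claim. The argument for $q^-$ is the same.

Finally, any point of $S^+$ and any point of $S^-$ differ by more than $M$ in at least one coordinate. By Step 2, a shortest path from $q^+$ to $q^-$ has at least $M+1$ edges besides its first and last. ∎

## 4. A distant polygon that uses almost every facet

Throughout this section, fix a simple $k$-polytope $G$ with $k+m$ facets, where $m>k$. Fix vertices $u,v$ of $G$ at distance $E+1$, where $E\ge1$.

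We first remove $u$ by a projective transformation. Choose coordinates in which $u=0$ and
$$G=\{z\ge0,\ \langle n_i,z\rangle\le1\ \ (1\le i\le m)\}.$$
Choose $\mu$ so large that $\mu\sum z_j>1$ at every other vertex, and that each $w_i=\mu(1,\dots,1)-n_i$ has positive entries. The map $z\mapsto z/(\mu\sum z_j-1)$ takes $G\cap\{\mu\sum z_j>1\}$ onto
$$G^\infty=\{\zeta\ge0,\ \langle w_i,\zeta\rangle\ge1\ \ (1\le i\le m)\}.$$

This system is nondegenerate. The graph of $G^\infty$ is that of $G$ with $u$ deleted, and its unbounded edges start at the neighbours of $u$. We use the same names for corresponding vertices.

Apply (F1) after truncating by a large bound on $\sum\zeta_j$. It shows that this description, including the tight sets, persists when the right-hand sides 1 are replaced by numbers close to 1.

The next lemma inserts a copy of $G^\infty$ along a 2-face. The potential on that face rises by up to $E$, while $m-k$ of the $m$ new facets round off one of its corners.

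**Lemma 5.** Let $P$ be a simple $(k+2)$-polytope with a potential $\delta$. Let $R$ be a 2-face, identified affinely with a polygon in $\mathbb R^2$, and let $p$ be a vertex of $R$. There is a simple $(k+2)$-polytope $P'$ with at most $m$ more facets, a potential $\delta'$, and a 2-face $R'$ such that:

**(a)** Every vertex of $P$ outside $R$ is a vertex of $P'$ outside $R'$, and $\delta'=\delta$ there.

**(b)** Up to affine equivalence, $R'$ arises from $R$ by replacing $p$ with $m-k+1$ consecutive vertices arbitrarily close to $p$, and moving the other vertices arbitrarily little.

**(c)** If the vertex $r'$ of $R'$ arises from the vertex $r$ of $R$, then
$$\delta'(r')=\min\{\delta(r)+E,\ \delta(p)+\operatorname{dist}_R(p,r)\}.$$

*Proof.* We apply Lemma 3 with the vectors $w_i$ above. We must choose the functions $\lambda_i$ and the potential $F$.

*The functions $\lambda_i$.* At most $k$ inequalities are tight at $v$. So we can choose a set $J$ of exactly $m-k$ indices with
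$$\kappa_i:=\langle w_i,v\rangle-1>0\qquad(i\in J).$$
Choose affine coordinates $(\xi,\gamma_0)$ on the plane of $R$ in which $p=0$ and the tangent cone of $R$ at $p$ is $\{\gamma_0\ge|\xi|\}$. Fix $\theta>0$ smaller than the value of $\gamma_0$ at every other vertex of $R$.

Fix distinct numbers $\sigma_i\in(-\frac12,\frac12)$ for $i\in J$. For small $\tau>0$, put
$$\gamma=\gamma_0+\tau,\qquad g_i=\gamma_0-\tau-2\sigma_i\tau\xi+\sigma_i^2\tau^2\quad(i\in J).$$
The lines $g_i=0$ are tangent to the parabola $\gamma_0=\tau+\xi^2$ at distinct interior points of $R$. Hence
$$R_\tau=R\cap\{g_i\ge0\text{ for all }i\in J\}$$
retains a part of every old side and has $m-k$ new sides. Its $m-k+1$ new vertices replace $p$, and they tend to $p$ as $\tau\to0$.

Define $Z$ by (2), with
$$\lambda_i=\gamma\quad(i\notin J),\qquad\quad \lambda_i=\gamma+\kappa_i(\gamma-g_i)\quad(i\in J).$$
Call the $k+m$ inequalities involving $\zeta$ the *fibre inequalities*.

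*The new 2-face.* The $k$ fibre inequalities corresponding to the facets at $v$ are all tight exactly on the plane $\zeta=\gamma(a)v$. On this plane, for $i\in J$,
$$\langle w_i,\zeta\rangle-\lambda_i(a)=\kappa_i\,g_i(a).$$
The slack of every remaining fibre inequality is a positive multiple of $\gamma$, which is positive on $R$. So $Z$ has a 2-face that projects isomorphically onto $R_\tau$.

Now perturb the constant terms of the $\lambda_i$ generically and very slightly. By (F2), the system for $Z$ becomes nondegenerate. The same $k$ equations still define the graph of an affine function of $a$. By (F1) in that plane, the 2-face persists, with slightly moved vertices.

*The graph of $Z$.* If $\tau$ and the perturbation are small enough, all the ratios $\lambda_i/\gamma_0$ are uniformly close to 1 on $R\cap\{\gamma_0\ge\theta\}$. Over each point of this set, the fibre of $Z$ therefore has the same tight sets as $G^\infty$. In particular, at most $k$ fibre inequalities are tight at any point there.

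So a vertex of $Z$ with $\gamma_0(a)\ge\theta$ is a pair $(r,g)$, where $r\ne p$ is a vertex of $R$ and $g\ne u$ is a vertex of $G$. Call all other vertices of $Z$ *special*. At a special vertex, the only sides of $R$ that can be tight are the two at $p$.

Adjacent vertices of $Z$ share $k+1$ tight inequalities. This has two consequences.

- If $(r,g)$ and $(r',g')$ are adjacent, then either $r=r'$ and $g,g'$ are adjacent in $G$, or $g=g'$ and $r,r'$ are adjacent in $R$.
- If $(r,g)$ is adjacent to a special vertex, they share a tight side of $R$. So $r$ is a neighbour of $p$.

*The potential.* Set $F=\delta(p)$ at special vertices, and
$$F(r,g)=\min\{\delta(r)+\operatorname{dist}_G(u,g)-1,\ \ \delta(p)+\operatorname{dist}_R(p,r)\}.$$
Along an edge between non-special vertices, each term of the minimum changes by at most 1. If $r$ is a neighbour of $p$, then $\delta(p)-1\le F(r,g)\le\delta(p)+1$. So $F$ is a potential.

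At an entrance over $r\ne p$, the vertex $g$ is a neighbour of $u$. There $F=\delta(r)$, because $\delta(r)\le\delta(p)+\operatorname{dist}_R(p,r)$. Entrances over $p$ are special, so there $F=\delta(p)$.

Lemma 3 now gives $P'$, $\delta'$ and $R'$ satisfying (a) and (b). The vertices of the new 2-face are the pairs $(r,v)$ with $r\ne p$, together with $m-k+1$ special vertices. This gives (c). ∎

Lemma 5 gains nothing at the corner being rounded. We therefore round many widely separated corners in turn, so that a path can profit from only one of them in each round.

**Proposition 6.** For all integers $s\ge1$ and $T\ge0$, there is a simple $(k+2)$-polytope $P$ with a vertex $o$ and a 2-face $R$ such that:

- $P$ has at most $8s(E+mT)+k+1$ facets;
- $R$ is affinely equivalent to an $M$-admissible polygon, where $M=sE+s(m-k)T$;
- every vertex of $R$ has distance at least $1+(8s-1)ET$ from $o$.

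*Proof.* We use induction on $T$. We maintain a potential $\delta$ with $\delta(o)=0$ that satisfies the stated lower bound on $R$.

For $T=0$, take the product of an $sE$-admissible polygon and a $k$-simplex. Such a polygon can be inscribed in the circle of radius $\sqrt5$. Let $R$ be the polygon over one vertex of the simplex, let $o$ be a vertex outside $R$, and let $\delta$ be the distance from $o$.

For the induction step, suppose that $R$ is $M$-admissible with $M\ge sE$, and that $\delta\ge D$ on $R$. In each square, number the vertices counterclockwise and select those numbered $E,2E,\dots,sE$. This gives vertices $p_1,\dots,p_{8s}$ at pairwise distance at least $E$ in $R$.

Apply Lemma 5 to these vertices one after another, keeping all vertices in their squares. This adds at most $8sm$ facets, and it adds $s(m-k)$ vertices to each square.

For a vertex $r$ of an intermediate polygon, let $\bar r$ be the vertex of $R$ from which it arises. The distance between two vertices $r,r'$ of an intermediate polygon is at least $\operatorname{dist}_R(\bar r,\bar r')$. We claim that after $j$ applications
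$$\delta(r)\ \ge\ D+(j-1)E+\min\big\{E,\ \operatorname{dist}_R(\bar r,\{p_1,\dots,p_j\})\big\}. \tag{7}$$

For $j=0$ this says $\delta\ge D$, the distance to the empty set being infinite. Suppose (7) holds for some $j<8s$. The vertex arising from $p_{j+1}$ then has potential at least $D+jE$. By Lemma 5(c), after the next application
$$\delta(r)\ge D+jE+\min\big\{E,\ \operatorname{dist}_R(\bar r,\{p_1,\dots,p_j\}),\ \operatorname{dist}_R(\bar r,p_{j+1})\big\}.$$
This is (7) for $j+1$.

For $j=8s$ we obtain $\delta\ge D+(8s-1)E$ on the whole polygon, as required. ∎

## 5. Joining two copies through the spindle

**Proposition 7.** Let $d\ge5$, and let $P$ be a simple $d$-polytope with $n$ facets. Suppose a 2-face $R$ is affinely equivalent to an $M$-admissible polygon $A$, and all its vertices have distance at least $D\ge1$ from a vertex $o$. Then there is a $d$-polytope with at most $2n+2d+2$ facets and diameter at least $2D+M+1$.

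*Proof.* Put $k=d-2$.

**The middle piece.** Take the spindle $Y$ of Section 3 with $B=A$. Relax its twelve inequalities $(+)$ and $(-)$ by small generic positive amounts. Let $X$ be the product of the result with $[-1,1]^{d-5}$.

Besides (A) and (B), the system for $X$ has $12+2(d-5)=2d+2$ inequalities, which we call *auxiliary*. It has three properties.

1. It is nondegenerate where $0<t<1$. This follows from (F2), since the subsystem (A), (B) is nondegenerate there.
2. Every edge path from $\{t=0\}$ to $\{t=1\}$ has at least $M+3$ edges. Indeed, all of (A) is tight when $t=0$, so the map of (F3) sends such vertices to $q^+$. Likewise it sends vertices with $t=1$ to $q^-$. Now use Proposition 4; the cube factor creates no shortcuts.
3. At $(q^+,0)$ only (A) is tight, and at $(q^-,0)$ only (B) is tight.

Choose $0<\theta<\frac12$ so that no vertex of $X$ has $t\in(0,\theta]\cup[1-\theta,1)$.

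**The plus system.** Write the coordinates on $\mathbb R^d$ as $(x,t,\eta_1,\dots,\eta_{k-1})$, where the $\eta_j$ are $y_1,y_2$ and the cube coordinates. Put $\eta_k=-\sum_{j<k}\eta_j$, and define
$$\ell_j=\eta_j+\rho+Kt\qquad(1\le j\le k).$$
By property 3, we can choose $\rho>0$ so small that all inequalities of $X$ other than (A) are strict on the simplex
$$\Sigma=\{x=0,\ t=0,\ \ell_j\ge0\text{ for all }j\}.$$
Then choose $K$ so large that every $\ell_j$ is positive on $X\cap\{t\ge\theta\}$.

Write $P$ in adapted coordinates with $R=A$. For each inequality (1), let $\hat f^0(x,t)$ be the linear form $t f^0(x/t)$. The *plus system* consists of the $n$ inequalities
$$\ell_j\ge0,\qquad\quad \hat f^0(x,t)+\varepsilon f^1(\ell_1,\dots,\ell_k)\ge0. \tag{8}$$
At $\varepsilon=0$ it consists of (A), together with inequalities that are strict on $X\cap\{t\ge\theta\}$.

Define the *minus system* in the same way, exchanging $x$ with $y$ and $t$ with $1-t$. At $\varepsilon=0$ it consists of (B), together with inequalities that are strict on $X\cap\{t\le1-\theta\}$.

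Let $X_\varepsilon$ be defined by the plus, minus and auxiliary inequalities. There are $2n+2d+2$ of them. The set $X_0\subseteq X$ is nonempty and bounded, so $X_\varepsilon$ is bounded for small $\varepsilon$.

**The two ends.** Homogenize with a variable $\omega$, so that $\mathbb R^d=\{\omega=1\}$. For $\varepsilon>0$, the map
$$(x,t,\eta,\omega)\longmapsto(x,t,z),\qquad z_j=\varepsilon(\eta_j+\rho\,\omega+Kt),$$
is a linear automorphism of $\mathbb R^{d+1}$. It identifies the homogenization of (8) with the cone generated by the points $(a,1,z)$ with $(a,z)\in P$.

Let $w=(a,z)$ be a vertex of $P$ outside $R$, so that $\sum z_j>0$. The preimage of $(a,1,z)$ has
$$\omega=\frac{\varepsilon^{-1}\sum z_j-kK}{k\rho},$$
which tends to $+\infty$ as $\varepsilon\to0$. Dividing by $\omega$ gives a point $w_\varepsilon\in\mathbb R^d$. It satisfies (8) with the same tight set as $w$.

As $\varepsilon\to0$, the point $w_\varepsilon$ converges to the point of $\Sigma$ with $\ell_j=k\rho z_j/\sum_i z_i$. At $\varepsilon=0$, all auxiliary and minus inequalities are strict on $\Sigma$. So for small $\varepsilon$, the point $w_\varepsilon$ is a vertex of $X_\varepsilon$ with $t<\theta$. Exactly $d$ inequalities are tight there, and they are independent. In particular, $X_\varepsilon$ has dimension $d$, and $w_\varepsilon$ has exactly $d$ neighbours.

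Adjacent vertices of $P$ outside $R$ give adjacent vertices of $X_\varepsilon$. So if $w$ has no neighbour in $R$, the neighbours of $w_\varepsilon$ are exactly the images of the neighbours of $w$.

Put $o^+=o_\varepsilon$. It follows that the first $D$ vertices of any path starting at $o^+$, counting $o^+$ itself, have $t<\theta$. In the same way, the minus system gives a vertex $o^-$ such that the last $D$ vertices of any path ending at $o^-$ have $t>1-\theta$.

**Crossing the middle.** Add the inequalities $\theta\le t\le1-\theta$ to the system for $X_0$. The result defines $X\cap\{\theta\le t\le1-\theta\}$. It is nondegenerate by property 1 and the choice of $\theta$. By (F1), this slab of $X$ has the same graph and tight sets as the corresponding slab of $X_\varepsilon$, for small $\varepsilon$.

A shortest path from $o^+$ to $o^-$, viewed as a curve, has a subarc from $t=\theta$ to $t=1-\theta$ whose interior lies strictly inside the slab. Transfer this subarc to the slab of $X$. By the choice of $\theta$, extending its first and last segments gives an edge path of $X$ from $\{t=0\}$ to $\{t=1\}$. By property 2, it has at least $M+2$ interior vertices.

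So our path has at least $M+2$ vertices with $\theta<t<1-\theta$. It has at least $2D+M+2$ vertices in all, and hence length at least $2D+M+1$. ∎

Propositions 6 and 7 together give the following.

**Corollary 8.** Let $k\ge3$. Suppose a simple $k$-polytope with $k+m$ facets, where $m>k$, has two vertices at distance $E+1\ge2$. Then for all $s\ge1$ and $T\ge0$ there is a $(k+2)$-polytope with at most
$$16s(E+mT)+4k+8$$
facets and diameter at least
$$\big(2(8s-1)E+s(m-k)\big)\,T+sE+3 .$$

## 6. The seven-dimensional input

The following is a case of Holt's theorem [Ho]. The proof is our rendering, through Lemma 3, of his idea of blending polytopes along faces.

**Proposition 9 (Holt).** For every $j\ge0$, we have $H(8+4j,\,7)\ge1+4j$.

*Proof.* Klee and Walkup [KW] constructed a simple 4-polytope $Q$ with nine facets and two vertices $u,v$ at distance five (see also [KS]). Four facets contain $u$, four others contain $v$, and the ninth contains neither.

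Let $\phi_1,\dots,\phi_4\ge0$ define the facets at $u$, and let $\psi\ge0$ define the ninth facet. These five functions form a basis of the affine functions on $\mathbb R^4$. Each function defining a facet at $v$ is positive at $u$, so its $\psi$-coefficient is positive. Hence the projective map $(\phi_1,\dots,\phi_4,\psi)/\sum\phi_i$ takes $Q\setminus\{u\}$ onto a polyhedron
$$Q^\infty=\{(a,\sigma):\ a\in\Delta,\ \sigma\ge0,\ \sigma\ge\lambda_i(a)\ \ (1\le i\le4)\}.$$
Here $\Delta$ is a tetrahedron and the $\lambda_i$ are affine. Put
$$Z=\Big\{(a,\zeta)\in\Delta\times\mathbb R^4_{\ge0}:\ \sum_l\zeta_l\ge\lambda_i(a)\ \ (1\le i\le4)\Big\}.$$

This system is nondegenerate. Where $\zeta\ne0$, this follows from simplicity of $Q$, because $\sum\zeta_l$ is independent of the vanishing coordinates. Where $\zeta=0$, it follows from simplicity of $Q$ along the facet $\psi=0$.

The map $(a,\zeta)\mapsto(a,\sum\zeta_l)$ sends faces of $Z$ onto faces of $Q^\infty$. So it sends vertices to vertices, adjacent vertices to equal or adjacent ones, and entrances to neighbours of $u$. The preimage of $v$ is a tetrahedral face, since $\psi(v)>0$.

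Now let $P$ be a simple 7-polytope with a tetrahedral face $R$ at distance at least $D\ge1$ from a vertex $o$. Identify $R$ with $\Delta$, and apply Lemma 3 with
$$\delta=\min\{\operatorname{dist}_P(o,\cdot),\,D\},\qquad F=D-1+\operatorname{dist}_Q(u,\text{image in }Q).$$
We obtain a simple 7-polytope with at most four more facets and a tetrahedral face at distance at least $D+4$ from $o$. Start with the 7-simplex and $D=1$, and repeat $j$ times. ∎

## 7. Proofs of the theorems

*Proof of Theorem 1.* For large $m$, apply Corollary 8 to a simple $k$-polytope with $k+m$ facets and diameter $E+1=H(k+m,k)$. As $T$ varies, the bounds on the number of facets form an arithmetic progression. Since $H(n,k+2)$ is nondecreasing in $n$, letting $T\to\infty$ gives
$$c_{k+2}\ \ge\ \Big(1-\frac1{8s}\Big)\frac{H(k+m,k)-1}{m}+\frac{m-k}{16m}.$$
Now let $s\to\infty$, and then $m\to\infty$. ∎

*Proof of Theorem 2.* Proposition 9 gives $c_7\ge1$. Theorem 1 then gives the stated bound for odd $d$. Taking prisms shows that $c_{d+1}\ge c_d$, which covers even $d$.

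For the explicit example, Proposition 9 with $j=15$ provides a simple 7-polytope with 68 facets and two vertices at distance 61. Apply Corollary 8 with $k=7$, $m=61$, $E=60$ and $s=5$. We obtain 9-polytopes with at most $4880T+4836$ facets and diameter at least $4950T+303$. For $T=65$ these numbers are $322{,}036$ and $322{,}053$. ∎

**Remark.** By Theorem 1, a counterexample in dimension 8 would follow from $c_6>15/16$. We do not know whether this inequality holds.
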